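# The area theorem for elliptic systems with complex $t$-independent coefficients, and the higher order Dirichlet problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the area integral and the nontangential maximal function of a solution have comparable $L^p$ norms, $0<p<\infty$, for every divergence form elliptic system in the half-space with bounded, complex, $t$-independent coefficients. The order is arbitrary, and no interior regularity or solvability is assumed. This settles a problem of Hofmann, Kenig, Mayboroda and Pipher. By the same method we solve the $L^p$ Dirichlet problem for self-adjoint systems of any order when $2<p<2n/(n-2)$. We also show that, in contrast with the second order case, the $L^2$ Dirichlet problem can fail.

## 1. Introduction

Let $n,m,N\ge1$ and $\mathbb H=\mathbb R^n\times(0,\infty)$. Let $\mathcal V$ be the space of arrays $(\xi_\alpha)_{|\alpha|=m}$ with $\alpha\in\mathbb N^{n+1}$ and $\xi_\alpha\in\mathbb C^N$. Let $A=A(x)$ be a measurable field of linear maps of $\mathcal V$, independent of $t$, such that $|A|\le\Lambda_0$ and
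$$\operatorname{Re}\int_{\mathbb R^{n+1}}\langle A\nabla^m\varphi,\nabla^m\varphi\rangle\ge\lambda_0\|\nabla^m\varphi\|_2^2\qquad(\varphi\in C_c^\infty),\tag{1.1}$$
where $0<\lambda_0\le1$. We write $Lu=0$ if $u\in H^m_{loc}$ and $\int\langle A\nabla^mu,\nabla^m\varphi\rangle=0$ for all test functions $\varphi$.

Let $W_R(X)$ be the ball of radius $R$ about $X=(x,t)$ in the hyperbolic metric $|dX|/t$. Then $W(X)=W_1(X)$ is a Whitney region. Put
$$g_W(X)=\big(\operatorname{avg}_{W(X)}|g|^2\big)^{1/2},\qquad U=\nabla^{m-1}u,\qquad w=t\,(\nabla^mu)_W,$$
$$\mathcal Nu(x)=\sup_{|y-x|<t}U_W(y,t),\qquad \mathcal Su(x)=\Big(\iint_{|y-x|<t}|\nabla^mu|^2\,t^{1-n}\,dy\,dt\Big)^{1/2}.$$
We say that $u$ has *boundary values* $g$ if $\operatorname{avg}_{W(x,t)}|U-g(x)|^2\to0$ as $t\to0$, for a.e. $x$.

**Theorem A.** *Let $Lu=0$ in $\mathbb H$ and $0<p<\infty$.*

1. *$\|\mathcal Su\|_p\le C\|\mathcal Nu\|_p$.*
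2. *If $\mathcal Su\in L^p$, then $\|\mathcal N(u-P)\|_p\le C\|\mathcal Su\|_p$ for some polynomial $P$ of degree less than $m$.*
3. *If $\mathcal Nu\in L^\infty$, then $t|\nabla^mu|^2dx\,dt$ is a Carleson measure of norm at most $C\|\mathcal Nu\|_\infty^2$.*
4. *If $\mathcal Nu\in L^p$ or $\mathcal Nu\in L^\infty$, then $u$ has boundary values.*

For $f\in C_c^\infty(\mathbb R^{n+1})$ let $\dot f=\nabla^{m-1}f(\cdot,0)$. Let $\dot W\!A^p$ be the $L^p$ closure of these arrays.

**Theorem B.** *Let $A=A^*$, $2<p<\infty$ and $(n-2)p<2n$. For each $g\in\dot W\!A^p$ there is a solution with $\mathcal Nu\in L^p$ and boundary values $g$. It is unique modulo polynomials of degree at most $m-2$, and $\|\mathcal Nu\|_p\approx\|\mathcal Su\|_p\approx\|g\|_p$.*

**Theorem C.** *Let $n=N=1$ and $m=2$. There are a Hermitian positive definite $A(x)$, constant on $x>0$ and on $x<0$, and $g\in\dot W\!A^2$, such that no solution with $\mathcal Nu\in L^2$ has boundary values $g$.*

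### Previous results

The equivalence of $\mathcal S$ and $\mathcal N$ is classical for harmonic functions [FS, D]. It was extended to real symmetric equations in [DJK], and to real symmetric constant coefficient systems in [DKPV]. For real scalar second order $t$-independent equations it is due to Kenig, Koch, Pipher and Toro [KKPT] when $n=1$, and to Hofmann, Kenig, Mayboroda and Pipher [HKMP] in general.

In [HKMP] the extension of the bound $\mathcal S\lesssim\mathcal N$ to complex $t$-independent coefficients is posed as an "(apparently difficult) open problem". To my knowledge, the available complex results all need extra structure, such as well-posedness of the Dirichlet problem (as in [AAM]) or $p$-ellipticity and a Carleson condition on $\nabla A$ [DP]. Parts 1, 3 and 4 of Theorem A are new already for $m=N=1$.

Part 2 was known for $m=1$, $p=2$ [AA], and in a range of $p$ depending on $L$ [AS]. Barton, Hofmann and Mayboroda [BHM1] proved the corresponding trace estimate for higher order equations when $1<p<2+\varepsilon$.

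For self-adjoint $A$ and $m=1$ the $L^2$ Dirichlet problem is solvable [JK, AAM]. For $m\ge2$ there is a theory for real constant coefficients in Lipschitz domains [PV, Sh]. For rough self-adjoint $t$-independent coefficients with $m\geq2$, the Neumann problem was solved in [BHM2, BHM3], and both papers leave the Dirichlet problem open. I know of no earlier solvability result for this class for any $p$. Theorem C shows that the restriction $p>2$ in Theorem B is needed. I do not decide the endpoint $p=2n/(n-2)$, or the case $p=2$ for real scalar equations.

### Method

The starting point is the key idea of [BHM1, §§4.3 and 6]. After repeated integration by parts in $t$, the pairing of a solution with a slowly varying test function is transferred to a potential for the adjoint operator. That potential is then controlled by Kato-type square function estimates.

We localize this idea to a single Whitney region, by applying the adjoint potential to the coefficients themselves. The result is Proposition 2.3: on solutions, $A$ acts weakly like an elliptic matrix $\bar A$ that satisfies the Dahlberg–Kenig–Pipher Carleson condition, with an error that is linear in a Carleson function.

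We also use the oscillating test functions of Murat and Tartar, compactness in the style of [AL], Savaré's translation argument [Sa], and a splitting as in [Sh].

### Conventions and quoted results

Constants depend only on $n,m,N,\lambda_0,\Lambda_0$ and the exponents, unless indicated. Put $d\mu=dx\,dt/t$. We call $b\ge0$ a *Carleson function* if $b^2d\mu$ is a Carleson measure. We say that $u$ has *source* $h$ if
$$\int\langle A\nabla^mu,\nabla^m\varphi\rangle=\int\langle h,\nabla^{m-1}\varphi\rangle$$
for all test functions $\varphi$. The multi-index $(0,\dots,0,m)$ is written $\perp$.

We use Carleson's lemma, the independence of $L^p$ norms from the aperture of cones [FS, CMS], and the following three results.

**(K)** *The Kato estimate* [AHMT]. If $H$ is a homogeneous divergence form system of order $2m$ on $\mathbb R^n$, with bounded coefficients satisfying the Gårding inequality, then $\|H^{1/2}v\|_2\approx\|\nabla^mv\|_2$.

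**(C)** *The Caccioppoli inequality* [B]. If $Lu=0$, then $w(X)^2\le C\operatorname{avg}_{W_2(X)}|U|^2$. Its boundary version is (6.1) below.

**(E)** *Constant coefficients.* Let a constant $A_0$ satisfy (1.1).

- The block $(A_0)_{\perp\perp}$ is invertible.
- Solutions are smooth, with the usual estimates, in the interior and up to a flat boundary on which they have zero Dirichlet data.
- For each horizontal frequency $\xi\ne0$, the resulting ODE in $t$ has no imaginary exponents. Its decaying solutions correspond bijectively, and smoothly in $\xi$, to their $m$ Dirichlet data.

## 2. Coarse-grained coefficients

For $v$ on $\mathbb R^n$, let $Dv$ be $\nabla^m$ of its $t$-independent extension. Testing (1.1) with $v(x)\eta(t/R)$ and letting $R\to\infty$ shows that $H=D^*A^*D$ satisfies the Gårding inequality on $\mathbb R^n$. Put
$$J_s=(1+s^{2m}H)^{-1},\quad \Theta_s=s^mJ_sD^*,\quad\tilde\Theta_s=s^mJ_s^*D^*,$$
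$$\mathcal P_s=(1-s^2\Delta)^{-1},\qquad\mathcal Q_s=s\nabla\mathcal P_s .$$

Call a family $(T_s)$ *local* if $\|1_ET_s1_F\|_{2\to2}\le Ce^{-c\operatorname{dist}(E,F)/s}$. Call it *quadratic* if $\|T_sg\|_{L^2(\mu)}\le C\|g\|_2$.

Products and adjoints of local families are local. The families $\mathcal P_s$, $\mathcal Q_s$, $\tilde\Theta_s$ and $s^j\nabla^j\Theta_s$ ($j\le m$) are local. Indeed, the defining forms remain coercive after conjugation by $e^\phi$ when $s^i|\nabla^i\phi|$ is small for $1\le i\le m$.

By (K), $H^{-1/2}D^*$ is bounded on $L^2$. The quadratic estimate for maximal accretive operators therefore shows that $\Theta_s$ is quadratic. The same holds for $\tilde\Theta_s$.

The next lemma is standard. Part (b) is an estimate of the type used in [BHM1, §6].

**Lemma 2.1.** *Let $T_s$ be local and quadratic, and let $b$ be a bounded matrix function.*

*(a) $\operatorname{avg}_{B(x,2s)}|T_sb|^2\le C$, and $|T_sb|$ is a Carleson function. The first bound uses only locality.*

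*(b) The family $g\mapsto T_s(b\,e^{s^2\Delta}g)$ is quadratic.*

*(c) Let $\Psi_s$ be Fourier multipliers with symbols $O(\min(s|\xi|,1/(s|\xi|)))$. For $g\in L^2(\mu)$ put $G_r=\int_r^\infty\Psi_sg(\cdot,s)\,ds/s$. Then $G_r\to G_0$ a.e. as $r\to0$, and*
$$\|G_r-e^{r^2\Delta}G_0\|_{L^2(\mu)}+\big\|\sup_r|G_r|\big\|_2\le C\|g\|_{L^2(\mu)}.$$

*Proof.* For (a), split $b$ over a ball and its dyadic annuli.

For (b), put $f=e^{s^2\Delta}g$. Locality gives
$$\operatorname{avg}_{B(x,s)}|T_s(bf)|^2\le C|f(x)|^2\operatorname{avg}_{B(x,s)}|T_sb|^2+Cs^{-n}\!\int e^{-c|y-x|/s}|f(y)-f(x)|^2dy .$$
Integrate against $\mu$, using Carleson's lemma for the first term and Plancherel's theorem for the second.

For (c), the symbol of $(1_{s>r}-e^{r^2\Delta})\Psi_s$ is $O(\min(r/s,s/r))$. Plancherel's theorem and Schur's test bound $G_0$ in $L^2$. They also bound both $e_r=G_r-e^{r^2\Delta}G_0$ and $r\partial_re_r$ in $L^2(\mu)$. Hence $e_r\to0$ a.e., and $\sup_r|e_r|^2\le2\int|e_r||\partial_re_r|\,dr$ is integrable. The maximal theorem finishes the proof. ∎

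**Lemma 2.2.** *For bounded $b$, the family $\mathcal Q_s\,b\,s^mD\Theta_s$ is quadratic. So is $s^j\nabla^j\Theta_s$ for $j<m$.*

*Proof.* Differentiating the resolvent gives
$$s\partial_s(s^mD\Theta_s)=2m\,\tilde\Theta_s^*\Theta_s.\tag{2.1}$$
Also $s^mD\Theta_sf\to0$ weakly as $s\to0$, since it is bounded in $L^2$ and $s^m\Theta_sf\to0$.

Let $g\in L^2(\mu)$ be supported in a compact range of $s$, and put $G_r=\int_r^\infty\mathcal Q_s^*g(\cdot,s)\,ds/s$. Then
$$\int_0^\infty\langle\mathcal Q_sb\,s^mD\Theta_sf,g(\cdot,s)\rangle\frac{ds}s=2m\int_0^\infty\langle\Theta_rf,\tilde\Theta_r(b^*G_r)\rangle\frac{dr}r .$$
By Lemma 2.1(b) and (c), this is $O(\|f\|_2\|g\|_{L^2(\mu)})$.

The second claim follows from the case $b=I$, because $\|s^j\nabla^jv\|_2\le C\|v\|_2+C\|\mathcal Q_ss^mDv\|_2$ for $j<m$. ∎

**Proposition 2.3.** *There is a compact set $\mathcal K$ of constant matrices satisfying (1.1) with constant $\lambda_0/2$, with the following property. To each $A$ one can attach a bounded Carleson function $\beta$ and a locally Lipschitz map $\bar A:\mathbb H\to\mathcal K$ such that*
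$$t|\nabla\bar A|\le C\beta,$$
*and such that*
$$\Big|\int\langle(A-\bar A(0,1))\nabla^mu,\Phi\rangle\Big|\le C\big(\beta(0,1)\|u\|_{H^m(O)}+\|h\|_{L^2(O)}\big)\|\Phi\|_{C^{m+1}}\tag{2.2}$$
*whenever $O\subset B(0,2)\times(0,3)$ is open, $u$ has source $h$ in $O$, and $\Phi\in C_c^\infty(O;\mathcal V)$. The construction commutes with dilations and horizontal translations.*

In particular, subtracting a polynomial and rescaling gives, for $X=(x,t)$ and $\Phi\in C_c^\infty(W(X))$,
$$\big|\operatorname{avg}_{W(X)}\langle(A-\bar A(X))\nabla^mu,\Phi\rangle\big|\le C\big(\beta\,(\nabla^mu)_W+t\,h_W\big)(X)\sum_{i\le m+1}t^i\|\nabla^i\Phi\|_\infty.\tag{2.3}$$

*Proof.* **Construction.** Acting on columns, define
$$\chi_s=-s^m\Theta_sA^*,\qquad q_s=A^*(I+D\chi_s).$$
Then $D^*q_s=-s^{-2m}\chi_s$. By (2.1),
$$s\partial_s(\mathcal P_sq_s)=-2\mathcal Q_s^*\mathcal Q_sq_s-2m\,\mathcal P_sA^*\tilde\Theta_s^*\Theta_sA^* .$$
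Put
$$\gamma(\cdot,s)=\sum_{j<m}s^{j-m}|\nabla^j\chi_s|+|\mathcal Q_sq_s|+|s\partial_s(\mathcal P_sq_s)|,$$
$$\beta(x,s)^2=\operatorname{avg}_{B(x,2s)}\gamma(\cdot,s)^2,\qquad\bar q(x,s)=\operatorname{avg}_{B(x,2s)}\mathcal P_sq_s .$$
By Lemma 2.2, each term of $\gamma$ has the form $|T_sA^*|$ with $T_s$ local and quadratic. So $\beta$ is a bounded Carleson function. Moreover $|\bar q|\le C_0$ for some $C_0\ge1$, and $s|\nabla\bar q|\le C\beta$.

From now on take $(x,s)=(0,1)$ and drop these arguments.

**A div-curl estimate.** For every $v\in H^m(O)$,
$$\Big|\int\langle\nabla^mv,(q-\bar q)\Phi\rangle\Big|\le C\beta\|v\|_{H^m(O)}\|\Phi\|_{C^{m+1}}.\tag{2.4}$$
It suffices to take $\Phi=\phi\mathbf e$, with $\phi$ real and $\mathbf e\in\mathcal V$ a unit vector. Write $\phi\nabla^mv=\nabla^m(\phi v)-g$. Here $g$ has compact support and $\|g\|_{H^1}\le C\|v\|_{H^m}\|\phi\|_{C^{m+1}}$.

Since $q$ is independent of $t$, the first term contributes $-\int\langle\phi v,\chi\mathbf e\rangle$, which has the required size. For the term $g$, use
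$$q-\bar q=(\mathcal P_1q-\bar q)-\operatorname{div}_x\mathcal Q_1q$$
and Poincaré's inequality $\|\mathcal P_1q-\bar q\|_{L^2(B(0,2))}\le C\|\mathcal Q_1q\|_{L^2(B(0,2))}$. This proves (2.4).

**The flux.** Test the equation with $\chi\Phi$. We have $\nabla^m(\chi\Phi)=(D\chi)\Phi+O(\beta\|\Phi\|_{C^m})$ in $L^2$. Hence, up to the right side of (2.2),
$$\int\langle A\nabla^mu,\Phi\rangle\approx\int\langle A\nabla^mu,(I+D\chi)\Phi\rangle=\int\langle\nabla^mu,q\Phi\rangle\approx\int\langle\bar q^*\nabla^mu,\Phi\rangle .$$
This is (2.2) with $\bar q^*$ in place of $\bar A$.

**Ellipticity.** Fix $\varphi\in C_c^\infty(B(0,2)\times(0,3))$ and put $\psi=\varphi+\chi\nabla^m\varphi$. Then $\|\psi-\varphi\|_2=O_\varphi(\beta)$. Integration by parts gives $\|\nabla^m\psi\|_2^2\ge\|\nabla^m\varphi\|_2^2-O_\varphi(\beta)$. By (2.4), modulo $O_\varphi(\beta)$,
$$\int\langle A^*\nabla^m\psi,\nabla^m\psi\rangle\equiv\int\langle q\nabla^m\varphi,\nabla^m\psi\rangle\equiv\int\langle\bar q\nabla^m\varphi,\nabla^m\psi\rangle\equiv\int\langle\bar q\nabla^m\varphi,\nabla^m\varphi\rangle .$$
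So any limit of matrices $\bar q$, along a sequence of coefficients with $\beta\to0$, satisfies (1.1) for these $\varphi$. By scaling it satisfies (1.1) for all $\varphi$.

Let $\mathcal K$ be the compact convex set of matrices of norm at most $C_0$ that satisfy (1.1) with constant $\lambda_0/2$. By compactness there is $\beta_0>0$ such that $\bar q^*\in\mathcal K$ whenever $\beta\le\beta_0$. Let $\bar A$ be the point of $\mathcal K$ nearest to $\bar q^*$ in the Hilbert–Schmidt norm. This projection is Lipschitz. Where $\beta\le\beta_0$ it changes nothing, and where $\beta>\beta_0$ the estimate (2.2) is trivial. ∎

## 3. The vertical drift of a solution

Fix a real radial $\rho\in C_c^\infty(B(0,1/4))$ with $\int\rho=1$. Fix a real $\zeta\in C_c^\infty(1,5/4)$ such that $\theta(\tau)=\zeta^{(m)}(\tau)/\tau$ has integral $1$. This is possible because $\int\theta=m!\int\zeta\tau^{-m-1}$. Write
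$$[g]_\kappa(x,s)=\iint\kappa(y,\tau)\,g(x+sy,s\tau)\,dy\,d\tau,\qquad\bar U=[U]_{\rho\otimes\theta}.$$
Then $|\bar U|\le CU_W$ and $s|\nabla\bar U|\le Cw$.

**Lemma 3.1.** *If $Lu=0$ in $\mathbb H$, then*
$$s\partial_s\bar U=s\operatorname{div}_xE+E_0,\qquad|E|\le Cw,\quad|E_0|\le C\beta w .$$

*Proof.* Call functions of this form *admissible*. Admissibility is preserved under multiplication by a bounded matrix $M$ with $s|\nabla_xM|\le C\beta$. We use the identities
$$[g]_{\partial_j\kappa}=-s\partial_{x_j}[g]_\kappa\quad(j\le n),\qquad[g]_{\partial_\tau\kappa}=-s[\partial_tg]_\kappa .$$
Differentiation gives
$$s\partial_s\bar U=\sum_{j\le n}s[\partial_jU]_{y_j\rho\otimes\theta}+s[\partial_tU]_{\rho\otimes\zeta^{(m)}}.$$
Since $\rho$ is radial, $y_j\rho=\partial_j\tilde\rho$ for some $\tilde\rho\in C_c^\infty(B(0,1/4))$. So the sum is admissible. It remains to show that $F=s[\nabla^mu]_{\rho\otimes\zeta^{(m)}}$ is admissible.

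If $\alpha=\alpha'+e_j$ with $j\le n$, then
$$F_\alpha=-s\partial_{x_j}\big(s[\partial_t\partial^{\alpha'}u]_{\rho\otimes\zeta^{(m-1)}}\big)$$
is admissible.

For the last component put $G=s[A\nabla^mu]_{\rho\otimes\zeta^{(m)}}$. The equation gives
$$G_\perp=-\sum_{\alpha\ne\perp}s\big[(A\nabla^mu)_\alpha\big]_{\partial^\alpha(\rho\otimes\zeta)}.$$
Each kernel on the right carries a horizontal derivative, so $G_\perp$ is admissible. By (2.3), $G=\bar AF+O(\beta w)$. Therefore
$$F_\perp=\bar A_{\perp\perp}^{-1}\Big(G_\perp-\sum_{\alpha\ne\perp}\bar A_{\perp\alpha}F_\alpha\Big)+O(\beta w)$$
is admissible. ∎

## 4. The local square function estimate

Put $\omega(y,\tau)=\tau^{1/2}(1+\tau+|y|)^{-n-1}$, and note that $\omega\in L^1(\mu)$. Write $W_R=W_R(0,1)$ and $W_R^-=W_R\cap\{\tau<1\}$.

**Lemma 4.1.** *For each $\varepsilon>0$ there are $R>1$ and $\delta>0$ with the following property. Suppose that $Lu=0$ in $\mathbb H$, that $\beta(0,e^R)\le\delta$, and that $\nabla_x\bar U=(1-\Delta_x)G$ in $W_R^-$. Then*
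$$w(0,1)^2\le\varepsilon\iint_{W_R}w^2\omega\,d\mu+\varepsilon\iint_{W_R^-}\frac{|G|^2}{\tau(1+|y|)^{n+1}}\,d\mu .$$

*Proof.* Suppose that this fails for $R=j$ and $\delta=e^{-j^2}$, with data $A_j,u_j,G_j$. Normalize $w_j(0,1)=1$, so that both integrals are at most $1/\varepsilon$.

Subtract polynomials of degree less than $m$ and pass to a subsequence. Then $u_j\rightharpoonup u$ in $H^m_{loc}(\mathbb H)$, $G_j\rightharpoonup G$ in $L^2_{loc}(\mathbb R^n\times(0,1))$, and $\bar A_j(0,e^j)\to A_0\in\mathcal K$. For a fixed test field $\Phi$, (2.2) at scale $e^j$ gives
$$\Big|\int\langle(A_j-\bar A_j(0,e^j))\nabla^mu_j,\Phi\rangle\Big|\le C_\Phi e^{Cj-j^2}.$$
So $u$ solves the constant coefficient system with matrix $A_0$.

Both integrals, with $R=\infty$, are finite for $u$ and $G$. The second gives $\sigma_k\to0$ such that $\nabla_x\bar U(\cdot,\sigma_k)\to0$ as tempered distributions. The first, with interior estimates, gives
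$$|\nabla^mu(y,\tau)|^2\le C\tau^{-n-5/2}(1+\tau+|y|)^{n+1}.\tag{4.1}$$
The other derivatives of $u$ obey similar polynomial bounds.

We claim that $\nabla^mu=0$. Let $v=\phi*_xu$, where $\hat\phi\in C_c^\infty(\mathbb R^n\setminus0)$. The horizontal Fourier transform of $(v,\dots,\partial_t^{2m-1}v)$ is a compactly supported distribution solving a linear ODE whose coefficients are smooth in $\xi$. Hence $v$ extends smoothly to $t=0$. Polynomial growth as $t\to\infty$ forces the unstable spectral component to vanish. Moreover
$$\nabla_x\nabla^{m-1}v(\cdot,0)=\lim_k\phi*\nabla_x\bar U(\cdot,\sigma_k)=0 .$$
Since $\xi\neq0$ on the support, $v$ has zero Dirichlet data. By (E), $v=0$.

Thus $u(\cdot,t)$ is a polynomial of bounded degree. By the equation and downward induction on the degree, its coefficients are polynomials in $t$. By (4.1), the polynomial $\nabla^mu$ tends to $0$ at infinity in the cone $|y|<\tau$. This proves the claim.

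By Rellich's theorem and (C), applied to $u_j-u$, we get $w_j(0,1)\to0$. This is a contradiction. ∎

For $\Omega\subset\mathbb H$, let $\Omega^R$ denote its hyperbolic $R$-neighbourhood.

**Proposition 4.2.** *There are $R_0$ and $C$ with the following property. Let $Lu=0$, let $F$ be a nonempty subset of a ball $B$ of radius $r$, and let $\Omega=\{(y,t):\operatorname{dist}(y,F)<t<r\}$. Then*
$$\iint_\Omega w^2d\mu\le C|B|\sup_{\Omega^{R_0}}U_W^2 .$$

*Proof.* Replace $\operatorname{dist}(y,F)$ by $d(y)=\max(\operatorname{dist}(y,F),\eta)$, and let $\eta\to0$ at the end. Then $I=\iint_\Omega w^2d\mu$ is finite.

Fix $\varepsilon$, take $R,\delta$ from Lemma 4.1, and put $R_0=R+5$. Constants written $C$ below do not depend on $\varepsilon$. Normalize $U_W\le1$ on $\Omega^{R_0}$. By (C), $w+|\bar U|\le C$ on $\Omega^{R+2}$.

A point of $\Omega^{R+2}\setminus\Omega$ has $y\in C_RB$, and its height is comparable to $d(y)$ or to $r$. Therefore
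$$\mu(\Omega^{R+2}\setminus\Omega)\le C_R|B| .$$

Take a cutoff $0\le\psi\le1$ that equals $1$ on $\Omega^R$, vanishes off $\Omega^{R+1}$, and satisfies $t|\nabla\psi|\le1$. Put $V=\psi\bar U$ and $\mathcal E=I^{1/2}|B|^{1/2}+|B|$. Lemma 3.1 and the Carleson property of $\beta$ give
$$s\partial_sV=s\operatorname{div}_x(\psi E)+E_0',\qquad\|\psi E\|^2_{L^2(\mu)}\le CI+C_R|B|,\qquad\|E_0'\|_{L^1(\mu)}\le C_R\mathcal E .$$

Fix $0<\tau<1$. With inner products in $L^2(\mathbb R^n)$ and $V=V(\cdot,s)$,
$$\tfrac12\,s\partial_s\langle\mathcal P_{s/\tau}V,V\rangle=-\|\mathcal Q_{s/\tau}V\|_2^2-\tau\operatorname{Re}\langle\psi E,\mathcal Q_{s/\tau}V\rangle+\operatorname{Re}\langle E_0',\mathcal P_{s/\tau}V\rangle .$$
The left side integrates to zero against $ds/s$, since $V$ has compact support in $\mathbb H$. Also $|\mathcal P_{s/\tau}V|\le C$. Hence
$$\int_0^\infty\|\mathcal Q_sV(\cdot,s\tau)\|_2^2\,\frac{ds}s\le C\tau^2I+C_R\mathcal E.\tag{4.2}$$

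The points $(x,s)\in\Omega$ with $\beta(x,e^Rs)>\delta$ have $\mu$-measure at most $C_R\delta^{-2}|B|$, and $w\le C$ at these points.

At every other point of $\Omega$ apply the rescaled Lemma 4.1 with
$$G(y,\tau)=\big(\mathcal Q_sV(\cdot,s\tau)\big)(x+sy).$$
This is allowed because $V=\bar U$ on $W_R(x,s)$. Now integrate in $(x,s)$. The measure $\mu$ is invariant under $(x,s)\mapsto(x+sy,s\tau)$, so (4.2) gives
$$I\le C_\varepsilon|B|+C\varepsilon I+C\varepsilon\int_{e^{-R}}^1(\tau^2I+C_R\mathcal E)\frac{d\tau}{\tau^2}\le C\varepsilon I+C_\varepsilon\mathcal E .$$
Choose $\varepsilon$ with $C\varepsilon\le1/2$. Then $I\le C|B|$. ∎

## 5. Proof of Theorem A

Part 3 is Proposition 4.2 with $F=B$. For the other parts we use good-$\lambda$ inequalities. Put
$$S_b(x)^2=\iint_{|y-x|<bt}w^2t^{-n}d\mu,\qquad\mathcal N_b(x)=\sup_{|y-x|<bt}U_W .$$
Then $\|S_b\|_p\approx\|\mathcal Su\|_p$ and $\|\mathcal N_b\|_p\approx\|\mathcal Nu\|_p$. Fix $b$ large. In particular $w(y,t)\le CS_b(x)$ when $|y-x|<4t$.

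**Part 1.** In $S_1$ and $S_2$, restrict $w$ to a compact subset of $\mathbb H$, so that their norms are finite. Let $Q$ be a Whitney cube of $\{S_2>\lambda\}$. There are $r\approx\ell(Q)$ and $z$ such that $Q\subset B(z,r)$ and $S_2(z)\le\lambda$. Put
$$F=\{x\in Q:S_1(x)>2\lambda,\ \mathcal N_b(x)\le\kappa\lambda\}.$$
For $x\in F$, the heights $t\geq r$ contribute at most $\lambda^2$ to $S_1(x)^2$. By Proposition 4.2,
$$\lambda^2|F|\le C\iint_\Omega w^2d\mu\le C\kappa^2\lambda^2|Q| .$$
Sum over $Q$, integrate in $\lambda$, and take $\kappa$ small. Since $\|S_2\|_p\le C\|S_1\|_p$, we obtain $\|S_1\|_p\le C\|\mathcal N_b\|_p$. Now let the compact set increase to $\mathbb H$.

**Part 2.** We have $w\le Ct^{-n/p}\|\mathcal Su\|_p$. So $\bar U(x,t)$ tends to a constant as $t\to\infty$. Subtract a polynomial to make this constant zero.

Put $V(\cdot,s)=\rho_s*\bar U(\cdot,s)$, where $\rho_s=s^{-n}\rho(\cdot/s)$. By Lemma 3.1,
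$$s\partial_sV=\sum_j(\partial_j\rho)_s*E_j-\sum_j(y_j\rho)_s*(s\partial_j\bar U)+\rho_s*E_0.\tag{5.1}$$
The kernels in the two sums have mean zero.

Suppose that $F$ is a compact subset of a ball $B$ of radius $r$, and that $S_b\le\lambda$ on $F$. Here it suffices to integrate over $t<r$ in $S_b$. Let $\Omega$ be as in Proposition 4.2. The part of $\Omega$ in any cone of aperture $1$ lies in the cone of aperture $3$ at a nearest point of $F$. So Fubini's theorem gives
$$\iint_\Omega w^2d\mu\le C\lambda^2|B|,\qquad\text{and hence}\qquad\iint_\Omega|E_0|\,d\mu\le C\lambda|B| .$$
For $x\in F$ and $s<r$, formula (5.1) involves only points of $\Omega$. Lemma 2.1(c) therefore gives
$$\int_F\sup_{s,s'\le r}|V(x,s)-V(x,s')|\,dx\le C\lambda|B|,\tag{5.2}$$
and shows that $V(x,s)$ converges as $s\to0$ for a.e. $x\in F$.

Let $M(x)$ be the oscillation of $V(x,\cdot)$ on $[\eta,1/\eta]$. It is continuous, and $M\le C_\eta S_b\in L^p$. Let $Q$ be a Whitney cube of $\{M>\lambda\}$, with $Q\subset B(z,r)$, $r\approx\ell(Q)$ and $M(z)\le\lambda$.

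If $x\in Q$ and $S_b(x)\le\kappa\lambda$, then $|V(x,s)-V(z,s)|\le C\kappa\lambda$ for $s\ge r$. If also $M(x)>2\lambda$ and $\kappa$ is small, then $V(x,\cdot)$ oscillates by more than $\lambda/2$ on $(0,r]$. By (5.2),
$$|\{M>2\lambda,\ S_b\le\kappa\lambda\}|\le C\kappa\,|\{M>\lambda\}| .$$
Thus $\|M\|_p\le C\|S_b\|_p$, uniformly in $\eta$. Finally, Poincaré's inequality gives $\mathcal Nu\le\sup_s|V|+CS_b$.

**Part 4.** By parts 1 and 3, the function $S_b$, truncated to $t<1$, is finite a.e. The argument for (5.2) shows that $V(x,s)$ converges a.e. By Poincaré's inequality, $\operatorname{avg}_{W(x,s)}|U-V(x,s)|^2$ is bounded by a tail of the convergent integral defining $S_b(x)^2$. ∎

## 6. Proof of Theorem B

Now assume $A=A^*$. For a dyadic cube $Q$ of side $\ell$, let $\mathcal D_k(Q)$ be its dyadic subcubes of side $2^{-k}\ell$. Put
$$T_Q=3Q\times(0,3\ell),\qquad T_Q^*=4Q\times(0,4\ell),$$
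$$e_Q(v)^2=\operatorname{avg}_{T_Q}|\nabla^mv|^2,\quad a_Q(v)^2=\operatorname{avg}_{T_Q^*}|\nabla^{m-1}v|^2,\quad h_Q^2=\ell^2\operatorname{avg}_{T_Q}|h|^2 .$$
A *null solution* in a box is a function in $H^m$ of the box, with source $h\in L^2$ and zero Dirichlet data on the bottom. For null solutions in $T_Q^*$, the boundary Caccioppoli inequality reads
$$e_Q(v)\le C\ell^{-1}a_Q(v)+C\ell\big(\operatorname{avg}_{T_Q^*}|h|^2\big)^{1/2}.\tag{6.1}$$

Given $\delta>0$, call $Q$ *good* if $\beta\le\delta$ somewhere in $Q\times(2n\ell,4n\ell)$, and *bad* otherwise. Since $\beta$ is a Carleson function,
$$\sum_{Q\subset R,\ Q\text{ bad}}|Q|\le C\delta^{-2}|R|.\tag{6.2}$$

Let $\dot H_0^m$ be the completion of $C_c^\infty(\mathbb H)$ under $\|\nabla^m\cdot\|_2$. For $f\in C_c^\infty(\mathbb R^{n+1})$, let $u_f\in f+\dot H_0^m$ be the Lax–Milgram solution of $Lu_f=0$.

### Two lemmas on null solutions

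**Lemma 6.1.** *If $v$ is a null solution in $T_Q$ and $0<\sigma\le2\ell$, then*
$$\frac1\sigma\int_{2Q\times(0,\sigma)}|\nabla^mv|^2\le C(e_Q+h_Q)^2|Q| .$$
*Consequently $\sum_{Q'\in\mathcal D_k(Q)}e_{Q'}^2|Q'|\le C(e_Q+h_Q)^2|Q|$, uniformly in $k$.*

*Proof.* Let $\ell=1$ and $e_Q+h_Q=1$. Take a real cutoff $\eta$ that equals $1$ on $2Q\times(0,2)$ and vanishes near the top and sides of $T_Q$. Extend $z=\eta v$ by zero and put $\varphi(x,t)=z(x,t)-z(x,t-\sigma)$.

The form $\mathfrak a(z,\varphi)=\int\langle A\nabla^mz,\nabla^m\varphi\rangle$ is Hermitian and invariant under vertical translation. Hence
$$\lambda_0\int_{t<\sigma}|\nabla^mz|^2\le\mathfrak a(\varphi,\varphi)=2\operatorname{Re}\mathfrak a(z,\varphi).$$
The equation gives
$$\mathfrak a(z,\varphi)=\int\langle A[\nabla^m,\eta]v,\nabla^m\varphi\rangle-\int\langle A\nabla^mv,[\nabla^m,\eta]\varphi\rangle+\int\langle h,\nabla^{m-1}(\eta\varphi)\rangle .$$
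The last two terms are $O(\sigma)$, since $\|\varphi\|_{H^{m-1}}\le C\sigma$. The first is also $O(\sigma)$: move the difference onto $[\nabla^m,\eta]v\in H^1$. ∎

For a null solution $v$ put
$$\mathcal M(\varphi)=\iint_{\mathbb H}\langle A\nabla^mv,\nabla^m\varphi\rangle-\langle h,\nabla^{m-1}\varphi\rangle .$$
We say that $v$ has *moment* $\nu$ if
$$\mathcal M(\varphi)=\int\langle\nu,\partial_t^{m-1}\varphi(\cdot,0)\rangle$$
for all smooth $\varphi=O(t^{m-1})$ that vanish near the top and sides of the box. Put $\nu_Q=\operatorname{avg}_{3Q}|\nu|$.

**Lemma 6.2.** *There is $C_*$ such that for each $k\ge1$ there are $\delta$ and $C_k$ with the following property. Let $Q$ be good, let $Q'\in\mathcal D_k(Q)$, and let $v$ be a null solution in $T_Q$.*

*(a) If $h=0$, then $e_{Q'}\le C_*e_Q$.*

*(b) If $v$ has moment $\nu$, then $e_{Q'}\le C_*2^{-k}e_Q+C_k(h_Q+\nu_Q)$.*

*Proof.* Suppose not. After scaling there are counterexamples $A_j,v_j$ with $\ell=e_Q=1$, $\delta\to0$ and $h_Q\to0$. In case (b), also $\nu_Q\to0$.

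Along a subsequence, $v_j\to v$ weakly in $H^m(T_Q)$ and strongly in $H^{m-1}(T_Q)$. By (2.2) at the good point, $A_j\nabla^mv_j\rightharpoonup A_0\nabla^mv$ in $L^2(T_Q)$ for some $A_0\in\mathcal K$. By (E), $v$ is smooth up to the bottom, with uniform bounds on $\frac52Q\times[0,2]$. So $|\nabla^{m-1}v|\le Ct$ there.

In case (b) the limit has moment zero. Integration by parts gives $(A_0\nabla^mv)_\perp=0$ on the bottom. The components $\partial^\alpha v$ with $\alpha\ne\perp$ vanish there by the Dirichlet condition. Hence $\partial_t^mv=0$ there as well, and $|\nabla^{m-1}v|\le Ct^2$.

By (6.1), $\limsup e_{Q'}(v_j)$ is at most $C$ in case (a), and at most $C2^{-k}$ in case (b). This is a contradiction if $C_*>C$. ∎

### A local estimate

**Proposition 6.3.** *If $2<p_0<\infty$ and $f\in C_c^\infty(5Q_0\times\mathbb R)$, then*
$$a_{Q_0}(u_f)\le C\big(\operatorname{avg}_{5Q_0}|\dot f|^{p_0}\big)^{1/p_0}.$$

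*Proof.* Let $\ell(Q_0)=1$ and $q=p_0'<2$. Take $h$ supported in $T_{Q_0}^*$ with $\|h\|_2=1$, and let $v\in\dot H_0^m$ have source $h$. Then $\|\nabla^mv\|_2\le C$. The functional $\mathcal M$ vanishes on $\dot H_0^m$, so
$$\iint\langle h,\nabla^{m-1}u_f\rangle=-\mathcal M(f).$$
We must show that $|\mathcal M(f)|\le C\|\dot f\|_{p_0}$.

**Step 1: the moment.** Summing Lemma 6.1 over unit cubes gives $\int_{t<\sigma}|\nabla^mv|^2\le C\sigma$.

Let $\varphi\in C_c^\infty(\mathbb R^{n+1})$ be $O(t^{m-1})$, and let $\eta\in C_c^\infty(-1,1)$ equal $1$ near $0$. Then $\mathcal M(\varphi)=\mathcal M(\eta(t/\sigma)\varphi)$, and
$$|\nabla^m(\eta(t/\sigma)\varphi)|\le C\sigma^{-1}|\partial_t^{m-1}\varphi(x,0)|+C_\varphi .$$
Letting $\sigma\to0$ gives $|\mathcal M(\varphi)|\le C\|\partial_t^{m-1}\varphi(\cdot,0)\|_2$. So $v$ has a moment with $\|\nu\|_2\le C$.

**Step 2: a maximal estimate.** Let $e^*(x)=\sup\{e_Q:x\in Q,\ \ell(Q)\le1\}$. We claim that
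$$\int_{Q_1}(e^*)^q\le C\quad\text{for every unit dyadic cube }Q_1.\tag{6.3}$$

Fix $k$ with $C_*2^{-k}\le1/4$, and take the corresponding $\delta$ and $C_k$. It suffices to consider the tree $\bigcup_{i\ge0}\mathcal D_{ik}(Q_1)$. Put
$$g_Q=1+\max_{Q\subset R\subset Q_1}(h_R+\nu_R),\qquad g^*=\sup_Qg_Q1_Q .$$
Then $\|g^*\|_{L^2(Q_1)}\le C$, by the maximal theorem and the bound $\sum_Rh_R^2|R|\le C$.

Every child $Q'$ of $Q$ in the tree satisfies $e_{Q'}\le C_1e_Q$. Choose $C_2\ge4C_k$ with $e_{Q_1}\le C_2$, and call $Q$ *high* if $e_Q>C_2g_Q$. Lemma 6.2(b) has two consequences.

- If $Q$ is good and high, then $e_{Q'}\le e_Q/2$ for each child $Q'$.
- If $Q$ is good and not high, then no child of $Q$ is high.

Let $Q$ be high, and let $R$ be its nearest ancestor that is not high, $j$ generations above it. Then $R$ is bad. If $i$ of the $j$ cubes from $R$ down to the parent of $Q$ are bad, then
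$$e_Q\le C_1^i\,2^{-(j-i)}e_R .$$
So $e_Q\le C_2g_R$ unless $i>cj$, where $c>0$ is fixed.

Let $\mathcal B_j(R)$ be the descendants of $R$ at depth $j$ for which $i>cj$. By (6.2) and the John–Nirenberg lemma, their total measure is at most $Ce^{-c'j}|R|$. Hölder's inequality and Lemma 6.1 give
$$\sum_{Q\in\mathcal B_j(R)}e_Q^q|Q|\le Ce^{-c'j(1-q/2)}g_R^q|R| .$$
Since $q<2$, this is summable in $j$. Sum over the bad cubes $R$ that are not high, and use Carleson's lemma. The total is at most $C\int(g^*)^q$, which proves (6.3).

**Step 3: the Neumann data.** Write $f_j=\partial_t^jf(\cdot,0)$. Since $\mathcal M$ depends only on Dirichlet data,
$$\mathcal M(f)=\sum_{j<m}\langle M_j,f_j\rangle,\qquad\|M_j\|_{H^{-m}(\mathbb R^n)}\le C .$$
Take a real radial $\psi$ with $\hat\psi\in C_c^\infty(\mathbb R^n\setminus0)$ and $\int_0^\infty\hat\psi(s\xi)^2ds/s=1$. Calderón's formula and the rapid decay of $\psi_s*f_j$ outside $7Q_0$ give
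$$\langle M_j,f_j\rangle=\int_0^1\!\!\int_{7Q_0}\langle\psi_s*M_j,\psi_s*f_j\rangle\,dx\frac{ds}s+O(\|f_j\|_2).$$
By the Littlewood–Paley and Poincaré inequalities, it suffices to prove
$$\Big\|\Big(\int_0^1|s^{m-1-j}\psi_s*M_j|^2\frac{ds}s\Big)^{1/2}\Big\|_{L^q(7Q_0)}\le C.\tag{6.4}$$

Fix $(x,s)$ and a unit vector $\mathbf e\in\mathbb C^N$, and put $A_0=\bar A(x,s)$. By (E), the system with matrix $A_0^*$ has a solution $\Psi$ with $\partial_t^i\Psi(\cdot,0)=\delta_{ij}\psi\mathbf e$ for $i<m$. It is a Schwartz function on $\overline{\mathbb H}$, uniformly for $A_0\in\mathcal K$. Put
$$\Psi_{x,s}(y,t)=s^{m-1-n}\Psi\big((y-x)/s,\,t/s\big).$$
Since $v\in\dot H_0^m$, we have $\iint\langle A_0\nabla^mv,\nabla^m\Psi_{x,s}\rangle=0$. Therefore
$$\langle s^{m-1-j}\psi_s*M_j(x),\mathbf e\rangle=\mathcal M(\Psi_{x,s})=\iint\langle(A-A_0)\nabla^mv,\nabla^m\Psi_{x,s}\rangle-\langle h,\nabla^{m-1}\Psi_{x,s}\rangle .$$

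Insert a partition of unity $1=\int\phi_Y\,t^{-n-1}dY$, where $Y=(y,t)$ and $\phi_Y$ is a bump in $W(Y)$ depending only on the hyperbolic distance to $Y$. Apply (2.3) to each piece. With
$$K(Y)=s^{-n-1}\big(1+|Y-(x,0)|/s\big)^{-3n-6},$$
the Cauchy–Schwarz inequality gives
$$|s^{m-1-j}\psi_s*M_j(x)|\le C\,b(x,s)\,d(x,s)+Cs\iint K\,h_W\,dY,$$
where
$$b^2=\iint K\big(\beta(Y)^2+|\bar A(Y)-\bar A(x,s)|^2\big)dY,\qquad d^2=\iint K\,(\nabla^mv)_W^2\,dY .$$
The term containing $h$ has $L^2(dx)$ norm $O(s^{1/2})$, so it is harmless in (6.4).

The function $b$ is a Carleson function. Indeed, for $Y=(x+sy,s\tau)$,
$$|\bar A(Y)-\bar A(x,s)|\le C|y|\int_0^1\beta(x+\sigma sy,s)\,d\sigma+C\Big|\int_1^\tau\beta(x+sy,s\sigma)\frac{d\sigma}\sigma\Big| .$$
The measure $\beta(x+sy,s\sigma)^2d\mu(x,s)$ has Carleson norm $O((1+|y|+\sigma)^n)$. Minkowski's inequality and the decay of $K$ then give the claim.

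Restrict $d$ to $7Q_0\times(0,1)$. For $|x'-x|<s$ we have $d(x,s)\le C(1+e^*(x'))$. By (6.3), the nontangential maximal function $d^*$ of $d$ satisfies $\|d^*\|_q\le C$. Chebyshev's inequality and Carleson's lemma give
$$\Big|\Big\{x:\int_0^1b^2d^2\frac{ds}s>\lambda^2\Big\}\Big|\le|\{d^*>\lambda\}|+\frac C{\lambda^2}\int\min(d^*,\lambda)^2 .$$
Integrating against $\lambda^{q-1}d\lambda$ proves (6.4). ∎

### Existence

Fix $2<p_0<p$ and put $\kappa=p-n(p/2-1)$. By hypothesis $\kappa>0$. Let $u=u_f$, and put
$$a_Q=a_Q(u),\qquad g_Q=\sup_{R\supset Q}\big(\operatorname{avg}_{5R}|\dot f|^{p_0}\big)^{1/p_0}.$$

Given $Q$, choose a polynomial $P$ of degree at most $m-2$ such that $\int_{5Q}\partial^\alpha(f-P)(x,0)\,dx=0$ for $|\alpha|\le m-2$. Let $\eta\in C_c^\infty(5Q\times\mathbb R)$ be a standard cutoff equal to $1$ near $\overline{4Q}\times\{0\}$. Write
$$u=P+u_{\eta(f-P)}+v .$$
Proposition 6.3 and Poincaré's inequality give $a_Q(u_{\eta(f-P)})\le Cg_Q$. The function $v$ is a null solution in $T_Q^*$ with zero source.

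Let $Q'\in\mathcal D_{k+1}(Q)$ have dyadic parent $\hat Q'$. Poincaré's inequality gives $a_{Q'}(v)\le C\ell(Q')e_{\hat Q'}(v)$. Together with (6.1), this yields
$$a_{Q'}\le\vartheta_{Q'}a_Q+C_3g_Q,\qquad\vartheta_{Q'}=C2^{-k}\,e_{\hat Q'}(v)/e_Q(v).$$
Here $C_3$ depends on $k$, and $\vartheta_{Q'}=0$ if $e_Q(v)=0$.

By Lemma 6.1, $\sum\vartheta_{Q'}^2|Q'|\le C4^{-k}|Q|$. Hence
$$\sum_{Q'}\vartheta_{Q'}^p|Q'|\le C2^{-k\kappa}|Q| .$$
Fix $k$ large, and take the corresponding $\delta$. By Lemma 6.2(a), $\vartheta_{Q'}\le1/2$ when $Q$ is good.

Put $b_Q=(a_Q-2C_3g_Q)_+$. Since $g_{Q'}\ge g_Q$,
$$b_{Q'}\le\vartheta_{Q'}\big(b_Q+2C_3g_Q1_{Q\text{ bad}}\big).$$
Let $B_i=\sum b_Q^p|Q|$ and $\Gamma_i=\sum_{Q\text{ bad}}(2C_3g_Q)^p|Q|$, both sums being over cubes of side $2^{-i(k+1)}$. Then
$$B_{i+1}\le\varrho\,(B_i+\Gamma_i),\qquad\varrho=C2^{-k\kappa}\le\tfrac12 .$$

For $\ell\ge1$ we have $\int_{t<4\ell}|U|^2\le C_f\ell^2$. So $\sum_{\ell(Q)=\ell}a_Q^p|Q|\le C_f\ell^{\kappa-p/2}$. As $k$ is large, it follows that $\varrho^iB_{-i}\to0$ as $i\to\infty$.

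We may therefore iterate from $-\infty$. Using (6.2), Carleson's lemma and the maximal theorem,
$$\sum_iB_i\le\sum_i\Gamma_i\le C\int\sup_{Q\ni x}g_Q^p\,dx\le C\|\dot f\|_p^p .$$
Since $\mathcal Nu\le C\sup_Q(b_Q+2C_3g_Q)1_Q$, with the supremum over these cubes, we obtain
$$\|\mathcal Nu_f\|_p\le C\|\dot f\|_p .$$

Hardy's inequality gives $\iint|U-\nabla^{m-1}f|^2t^{-2}<\infty$, so $u_f$ has boundary values $\dot f$. Existence for all $g\in\dot W\!A^p$ follows by density, using (C) and the maximal estimate. The norm equivalences follow from $|g|\le\mathcal Nu$ and Theorem A.

### Uniqueness

We prove slightly more: *if $Lu=0$, $\mathcal Nu\in L^2+L^p$, and the boundary values vanish, then $U=0$.*

For bounded $B\subset\mathbb R^n$, dominated convergence gives $\int_{B\times(0,\sigma)}|U|^2=o(\sigma)$. Hence, for $j\le m-2$, the trace $\partial_t^ju(\cdot,0)$ exists and is annihilated by $\nabla_x^{m-1-j}$. Subtract a polynomial of degree at most $m-2$ to make these traces zero. Poincaré's inequality and (C) show that $t\nabla^mu$ is square integrable on bounded sets, and that
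$$\int_{B\times(\sigma,2\sigma)}|\nabla^ju|^2=o(\sigma^{2(m-j)-1}),\qquad0\le j\le m .$$

Let $\Phi\in C_c^\infty(\mathbb H;\mathcal V)$. Let $v\in\dot H_0^m$ solve $\int\langle A\nabla^mv,\nabla^m\varphi\rangle=\int\langle\Phi,\nabla^m\varphi\rangle$. Since $\Phi$ is smooth, Lemma 6.1 applies to $v$ and gives
$$\int_{B\times(0,2\sigma)}|\nabla^jv|^2=O(\sigma^{2(m-j)+1}).$$

Take a real $\eta\in C_c^\infty(\mathbb R^{n+1})$. Put $\eta_\sigma=\eta\,\eta_0(t/\sigma)$, where $\eta_0$ is smooth, vanishes on $(0,1)$, and equals $1$ on $(2,\infty)$. The two equations give
$$\int\langle\Phi,\nabla^m(\eta_\sigma u)\rangle=\int\langle A\nabla^mv,[\nabla^m,\eta_\sigma]u\rangle-\int\langle A[\nabla^m,\eta_\sigma]v,\nabla^mu\rangle .$$
By the two preceding estimates, the terms in which a derivative falls on $\eta_0$ tend to zero with $\sigma$. By Hardy's inequality, the others are at most $C_{u,\eta}\|\Phi\|_2$. So $\eta u\in H^m(\mathbb H)$, and $u$ is a null solution in every box.

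Fix $Q'$ and let $Q$ run through its ancestors. Lemma 6.1 and (6.1) give
$$e_{Q'}^2|Q'|\le C\ell(Q)^{n-2}a_Q^2\le C_u\,\ell(Q)^{n-2-2n/p}\to0 .$$
Hence $\nabla^mu=0$, and so $U=0$. ∎

## 7. Proof of Theorem C

We construct a solution, homogeneous of degree $\kappa=3/2+i\sigma$, that vanishes to third order on the boundary away from the origin.

**Parameters.** Let $f(z)=z^{1/2-i\sigma}$, with the principal branch. Put
$$z_1=-1+i\varepsilon,\quad z_2=-e^\pi+i\varepsilon y,\quad z_3=\bar z_1,\quad z_4=\bar z_2,$$
$$P(z)=\prod_j(z-z_j),\qquad c_j=f(z_j)/P'(z_j).$$
We have $f(-r\pm i0)=\pm ie^{\pm\pi\sigma}r^{1/2-i\sigma}$. So $\varepsilon\sum c_j$ extends smoothly to $\varepsilon=0$, where it equals
$$\frac{\cosh\pi\sigma}{(e^\pi-1)^2}\Big(1+y^{-1}e^{\pi/2-i\pi\sigma}\Big).$$
As a map from $(\sigma,y)\in\mathbb R^2$ to $\mathbb C$, this has a nondegenerate zero at $(1,e^{\pi/2})$. By the implicit function theorem, for each small $\varepsilon>0$ there are nearby $\sigma,y$ with
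$$\textstyle\sum_jc_j=0.\tag{7.1}$$

Put
$$d_+=\frac{f(z_1)-f(z_2)}{z_1-z_2},\qquad d_-=\frac{f(z_3)-f(z_4)}{z_3-z_4}.$$
Then $d_+/d_-\to-e^{2\pi}$ as $\varepsilon\to0$. We claim that this ratio is real.

By (7.1), $f$ agrees at the four points with a polynomial $\pi_0+\pi_1z+\pi_2z^2$. Thus
$$d_+=\pi_1+\pi_2(z_1+z_2),\qquad d_-=\pi_1+\pi_2(\bar z_1+\bar z_2).$$
Since $d_+\ne d_-$, we have $\pi_2\ne0$. The identity $f(z)\overline{f(\bar z)}=z$ gives
$$(\pi_0+\pi_1z+\pi_2z^2)(\bar\pi_0+\bar\pi_1z+\bar\pi_2z^2)-z=|\pi_2|^2P(z).$$
Comparing cubic coefficients yields $\operatorname{Re}(\pi_1/\pi_2)=-\operatorname{Re}(z_1+z_2)$. So both $d_\pm/\pi_2$ are purely imaginary, which proves the claim.

Fix $\varepsilon$ small. The ratio is then negative, so there is $\theta\in(0,1)$ with
$$\theta d_-+(1-\theta)d_+=0.\tag{7.2}$$

**The operator.** Let
$$D_+=(\partial_x-z_1\partial_t)(\partial_x-z_2\partial_t),\qquad D_-=(\partial_x-z_3\partial_t)(\partial_x-z_4\partial_t).$$
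For $x>0$ define the Hermitian matrix $A$ by
$$\langle A\nabla^2u,\nabla^2u\rangle=\theta|D_+u|^2+(1-\theta)|D_-u|^2+2\delta\big(|u_{xt}|^2-\operatorname{Re}u_{xx}\bar u_{tt}\big).$$
For $\delta=0$ this form is semidefinite, and its kernel is spanned by a real vector $(\xi_1,\xi_2,\xi_3)$. We have $\xi_2^2\ne\xi_1\xi_3$. Otherwise the vector would be a multiple of $(a^2,ab,b^2)$ with $(a,b)$ real and nonzero, and then $(a-z_1b)(a-z_2b)=0$, which is impossible. So $A$ is positive definite for a small real $\delta$ of the appropriate sign.

Define $A$ for $x<0$ so that the form is invariant under $x\mapsto-x$. The $\delta$ term is a null Lagrangian, so $L=D_+D_-$ in $x>0$.

**The solution.** For $x\ge0$ put
$$u(x,t)=\sum_jc_j(t+z_jx)^\kappa .$$
Then $Lu=0$ in the open quadrant. By (7.1), $u(0,t)=0$, so the odd extension of $u$ lies in $H^2_{loc}(\mathbb H)$.

Even test functions pair to zero with $u$ by symmetry. An odd test function $\varphi$ vanishes on $x=0$, so integration by parts gives
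$$\iint_{\mathbb H}\langle A\nabla^2u,\nabla^2\varphi\rangle=-2\int_0^\infty\big(\theta D_+u+(1-\theta)D_-u-\delta u_{tt}\big)(0^+,t)\,\overline{\varphi_x(0,t)}\,dt .$$
On $x=0^+$ we have $u_{tt}=0$ and $D_\pm u=\kappa(\kappa-1)t^{\kappa-2}d_\mp$. The integral therefore vanishes by (7.2). Hence $Lu=0$ in $\mathbb H$.

For $x>0$ and $0\le k\le3$, the function $\partial_t^ku(x,0)$ is a nonzero multiple of $x^{\kappa-k}\sum_jz_j^{2-k}/P'(z_j)$. The sum is zero for $k=0,1,2$, and equals $-1/P(0)\neq0$ for $k=3$. So $\nabla\partial_tu$ is nonzero, is homogeneous of degree $-1/2+i\sigma$, and vanishes on the boundary away from the origin.

Put $v(x,t)=\partial_tu(x,t+1)$. By $t$-independence, $Lv=0$. The boundary values $g=\nabla v(\cdot,0)$ are $O((1+|x|)^{-3/2})$. They lie in $L^2(\mathbb R;\mathbb C^2)$, which equals $\dot W\!A^2$ when $n=1$. By homogeneity,
$$\mathcal Nv(x)\approx(1+|x|)^{-1/2}\in L^4\setminus L^2 .$$
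By the uniqueness in $L^2+L^4$ proved in Section 6, any solution with boundary values $g$ and maximal function in $L^2$ would differ from $v$ by a constant. So no such solution exists. ∎
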